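\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\zz}[1]{\mathbb #1}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}
\title[Complete Convergence and Critical Slowing Down]{Complete
Convergence and Critical Slowing Down in the Northeast Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \emph{northeast model}, each site of $\zz{Z}^{2}$ whose south
and west neighbors both carry spin $1$ resamples its spin from the
Bernoulli-$p$ law at rate one, and no other site can change. The model
has a phase transition at a point $p_{c}$ determined by oriented
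percolation. All stationary measures are identified, for every $p$. For
$p\geq p_{c}$ the process is shown to converge to an explicit limit from
\emph{every} initial configuration. For $p>p_{c}$ the convergence is
exponentially fast; in particular, it is exponentially fast from every
product measure of density greater than $p_{c}$. Finally, the slowing
down at the transition is shown to be polynomial: the spectral gap lies
between two powers of $p-p_{c}$, and at $p=p_{c}$ correlations decay
polynomially and the relaxation time in a square is polynomial in its
side.
\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{northeast model} is a Markov process $\xi_{t}$ with values in
$\{0,1\}^{\zz{Z}^{2}}$. Call $x-(1,0)$ and $x-(0,1)$ the \emph{parents}
of the site $x$. While both of its parents have spin $1$, a site is
\emph{reset} at rate one, its spin being replaced by $1$ with probability
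$p\in(0,1)$ and by $0$ with probability $q=1-p$. There are no other
transitions. The product Bernoulli-$p$ measure $\nu_{p}$ is reversible.
Put $p_{c}=1-\beta_{c}$, where $\beta_{c}\in[\frac12,1)$ is the threshold
for oriented site percolation on $\zz{Z}^{2}$.

Kordzakhia and Lalley \cite{KL} proved that $\nu_{p}$ is ergodic exactly
when $p\geq p_{c}$, and classified the stationary measures that are both
ergodic and translation invariant. They obtained convergence to
$\nu_{p}$ from $\nu_{p}$-almost every initial configuration for
$p>p_{c}$, and exponential decay of equilibrium correlations for
$p>2/3$. They conjectured that the last statement holds for all
$p>p_{c}$, and pointed to the behavior of the spectral gap as
$p\downarrow p_{c}$ as the signature of the transition. The conjecture
was proved by Cancrini, Martinelli, Roberto and Toninelli \cite{CMRT},
who showed that the gap is positive for $p>p_{c}$. In the same range, the
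mixing time in an $n\times n$ square with boundary spins $1$ was shown to
be $O(n\log n)$ by Chleboun and Martinelli \cite{CM} and $O(n)$ by
Chleboun \cite{Ch}. Lin and Smith \cite{LS} have since proved cutoff, as
well as the shape conjecture of \cite{KL}.

These results leave two questions open. First, each of them has a source
of equilibrium, either a boundary of $1$s or an initial state drawn from
$\nu_{p}$ to the southwest. Without such a source, exponential
convergence was known for $p$ close to $1$ and product initial laws, by
work of Hartarsky and Toninelli \cite{HT} on general constraints; see
\cite[ch.~7]{HTbook} for a survey. Second, they give no polynomial bound
at or near $p_{c}$, and the critical case is listed as open in
\cite{Ch}. We answer both questions.

A \emph{path} is a sequence of sites each of which is a parent of the one
before; it is a \emph{$0$-path} if all its sites have spin $0$. The
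\emph{depth} $d_{x}(\sigma)$ of a site $x$ in a configuration $\sigma$ is
the supremum of the number of sites in a $0$-path that begins at a parent
of $x$. The sites in $F(\sigma)=\{x: d_{x}(\sigma)=\infty\}$ can never be
reset, and we call them \emph{frozen}. Let $\mu^{\sigma}$ be the product
measure under which the spins in $F(\sigma)$ agree with $\sigma$ and all
other spins are Bernoulli-$p$.

\begin{theorem}\label{theorem:1}
For every $p\in(0,1)$, the stationary measures of the northeast model are
exactly the mixtures of the measures $\mu^{\sigma}$. If $p\geq p_{c}$,
then for every initial configuration $\sigma$ the law of $\xi_{t}$
converges weakly to $\mu^{\sigma}$. In particular, it converges to
$\nu_{p}$ if and only if $\sigma$ has no infinite $0$-path.
\end{theorem}

Write $P^{\sigma}$ for the law of the process started at $\sigma$ and
$\tau_{x}$ for the time of the first reset at $x$. For a finite set
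$\Lambda$, let $\|\cdot\|_{\Lambda}$ be the total variation distance
between marginals on $\Lambda$.

\begin{theorem}\label{theorem:2}
For every $p>p_{c}$ there is a constant $\alpha=\alpha(p)>0$ such that
for all $\sigma$, all finite $\Lambda$ and all $t\geq0$,
\begin{equation}\label{eq:main}
\|P^{\sigma}\{\xi_{t}\in\cdot\}-\mu^{\sigma}\|_{\Lambda}
\leq\sum_{x\in\Lambda\setminus F(\sigma)}P^{\sigma}\{\tau_{x}>t\}
\leq 4\sum_{x\in\Lambda\setminus F(\sigma)}e^{d_{x}(\sigma)-\alpha t}.
\end{equation}
If also $p'>p_{c}$, then there are $A,\alpha'>0$, depending only on $p$
and $p'$, such that
\begin{equation}\label{eq:quench}
\|P^{\nu_{p'}}\{\xi_{t}\in\cdot\}-\nu_{p}\|_{\Lambda}\leq
A|\Lambda|e^{-\alpha' t}.
\end{equation}
\end{theorem}

The linear dependence on the depth is of the right order, because a
$0$-path must be undone one site at a time. The condition $p'>p_{c}$
cannot be weakened. Since a square can be bordered by frozen $1$s,
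(\ref{eq:main}) contains the $O(n)$ mixing bound of \cite{Ch} for this
model. Convergence from every unblocked configuration was known for the
one-dimensional east model \cite{CMST}, where a single spin $1$ suffices
to drive the relaxation.

Let $\gap(p)$ denote the spectral gap of the generator in
$L^{2}(\nu_{p})$.

\begin{theorem}\label{theorem:3}
There are constants $c,C,\kappa,\varepsilon\in(0,\infty)$ for which the
following hold.
\begin{enumerate}
\item[(a)] For $p\geq p_{c}$, the spectral gap in an $n\times n$ square
with the outside spins held at $1$ is at least $(2n)^{-\kappa}$. For
$p=p_{c}$ and $n\geq2$ it is at most $C(\log n)/n$.
\item[(b)] For $p_{c}<p\leq 3/4$ one may take $\alpha\geq
c(p-p_{c})^{\kappa}$ in Theorem \ref{theorem:2}, and
\[
c(p-p_{c})^{\kappa}\leq\gap(p)\leq 8(p-p_{c}).
\]
\item[(c)] For $p=p_{c}$ and $t\geq1$,
\[
c\,t^{-1}\leq\Cov_{\nu_{p}}(\xi_{0}(0),\xi_{t}(0))\leq
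C\,t^{-\varepsilon},
\]
and $P^{\sigma}\{\tau_{x}>t\}\leq C(d_{x}(\sigma)+1)^{2}t^{-\varepsilon}$
for all $\sigma$ and $x$.
\end{enumerate}
\end{theorem}

The substance of Theorem \ref{theorem:3} is that relaxation is \emph{at
least} polynomially fast. The opposite bounds are easy, and a lower bound
of polynomial type at $p_{c}$ already appears in \cite{CMRT}. Power laws
were previously known for the analogous model on a tree \cite{CMRT2}. We
do not identify the exponents.

Section \ref{sec:bg} develops the regeneration property of \cite{KL} and
states two estimates, one on oriented percolation and one on the gap in a
slab. Theorem \ref{theorem:1} is proved in sec.~\ref{sec:ergodicity}, and
Theorems \ref{theorem:2} and \ref{theorem:3} in sec.~\ref{sec:decay}. The
two estimates are proved in secs.~\ref{sec:perc} and \ref{sec:slab}, and
sec.~\ref{sec:open} lists what remains open. Throughout, $c$ and $C$ are
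positive absolute constants whose values may change.

\section{Construction}\label{sec:bg}

\subsection{Clocks and Coins}\label{ssec:clocks}
We use the construction of \cite[sec.~2]{KL}. Each site $x$ has a
rate-one Poisson clock and Bernoulli-$p$ coins
$U^{x}_{0},U^{x}_{1},\dotsc$, all independent. If both parents of $x$
have spin $1$ at the $k$th ring of its clock, then $x$ is reset to
$U^{x}_{k}$. The coin $U^{x}_{0}$ is a spare. An \emph{ancestor} of $x$
is a site other than $x$ on a path from $x$. The reset times at $x$ are
determined by the clock at $x$ and by the initial spins, clocks and coins
of its ancestors. On local functions the generator is
\[
\mathcal{L}f=\sum_{x}c_{x}(\nu_{x}f-f),
\]
where $c_{x}$ is the product of the spins at the parents of $x$ and
$\nu_{x}$ averages over the spin at $x$. Local functions form a core.

If $x_{1},\dotsc,x_{n}$ is a $0$-path of $\sigma$ that begins at a parent
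of $x$, then $x$ cannot be reset until the clocks at
$x_{n},\dotsc,x_{1},x$ have rung in that order. Hence
\begin{equation}\label{eq:speed}
P^{\sigma}\{\tau_{x}\leq t\}\leq P\{\operatorname{Poisson}(t)>n\}
\qquad\text{if } d_{x}(\sigma)\geq n.
\end{equation}
In particular, frozen sites are never reset.

\subsection{Regeneration}\label{ssec:regeneration}
Define
\[
\zeta_{t}(x)=\xi_{t}(x)\ \text{ if }\tau_{x}\leq t,\qquad
\zeta_{t}(x)=U^{x}_{0}\ \text{ if }\tau_{x}>t.
\]
Part (i) of the next lemma is a restatement of \cite[Proposition~1]{KL}.
Part (ii) turns it into a bound on $0$-paths that is valid for every
initial state.

\begin{lemma}\label{lemma:regen}
Fix $\sigma$ and $t$. Under $P^{\sigma}$:
\begin{enumerate}
\item[(i)] $\zeta_{t}$ has law $\nu_{p}$.
\item[(ii)] Every $0$-path of $\xi_{t}$ consists of an initial segment of
sites not yet reset, which is a $0$-path of $\sigma$, followed by a final
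segment which is a $0$-path of $\zeta_{t}$. Either segment may be empty.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\zeta_{t}(x)=U^{x}_{k(x)}$, where $k(x)$ is the index of the
last ring before $t$ that reset $x$, or $0$ if there was none. In a
finite set $\Lambda$, choose a site $x$ that is not an ancestor of any
other. Neither $k(x)$ nor the values of $\zeta_{t}$ on
$\Lambda\setminus\{x\}$ depend on the coins at $x$. So $\zeta_{t}(x)$ is
Bernoulli-$p$ and independent of those values, and (i) follows by
induction on $|\Lambda|$.

Suppose that $x$ has been reset by time $t$ and that a parent $y$ of $x$
has $\xi_{t}(y)=0$. The spin at $y$ was $1$ when $x$ was reset, so $y$
has been reset too. Thus a $0$-path that enters the set of reset sites
stays in it, which is (ii).
\end{proof}

The configuration equal to $\sigma$ on $F(\sigma)$ and to $\zeta_{t}$
elsewhere has law $\mu^{\sigma}$. It agrees with $\xi_{t}$ at all frozen
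sites and all reset sites, so for every $p$,
\begin{equation}\label{eq:tv}
\|P^{\sigma}\{\xi_{t}\in\cdot\}-\mu^{\sigma}\|_{\Lambda}
\leq\sum_{x\in\Lambda\setminus F(\sigma)}P^{\sigma}\{\tau_{x}>t\}.
\end{equation}
Let $K_{x}(\sigma)$ consist of $x$ and all sites on $0$-paths that begin
at a parent of $x$, and put
\[
\theta_{n}=\theta_{n}(p)=\nu_{p}\{d_{0}\geq n\}.
\]
If $d=d_{x}(\sigma)<\infty$, then $|K_{x}(\sigma)|\leq(d+1)(d+2)/2$. By
part (ii), the event $d_{x}(\xi_{t})\geq d+n$ forces
$d_{y}(\zeta_{t})\geq n$ for some $y\in K_{x}(\sigma)$. Therefore
\begin{equation}\label{eq:tight}
P^{\sigma}\{d_{x}(\xi_{t})\geq d+n\}\leq(d+1)^{2}\theta_{n}
\qquad\text{for all } t\geq0,\ n\geq1.
\end{equation}

\subsection{Finite Volumes}\label{ssec:finite}
For a finite set $D$, the \emph{chain on $D$} is the northeast model with
all spins outside $D$ held at $1$. It is irreducible and reversible for
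$\nu_{p}$, with Dirichlet form
\[
\mathcal{E}_{D}(f)=\sum_{x\in D}\nu_{p}(c_{x}\Var_{x}f).
\]
Denote its spectral gap by $\gap(D)$.

Other boundary conditions reduce to this one. Given a finite set $B$ and
a configuration, call $x\in B$ \emph{blocked} if some $0$-path beginning
at a parent of $x$ contains a site outside $B$. Call $x$ \emph{free}
otherwise.

\begin{lemma}\label{lemma:cubes}
Hold the spins outside $B$ fixed. Then $\{0,1\}^{B}$ is partitioned into
cubes, each obtained from any of its elements by varying the spins in the
set $N$ of free sites. On each cube the set $N$ is constant, the blocked
sites have $c_{x}=0$, and the dynamics is the chain on $N$.
\end{lemma}

\begin{proof}
If a parent of $x$ has spin $0$ and is blocked or outside $B$, then $x$
is blocked. So all parents of sites of $N$ that are not in $N$ have spin
$1$, and the sites of $N$ remain free however the spins in $N$ are
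changed. A $0$-path that blocks a site, stopped on first leaving $B$,
contains no free site. So blocked sites remain blocked, and each of them
has a parent with spin $0$.
\end{proof}

\subsection{Two Estimates}\label{ssec:estimates}
A \emph{layer} is a level set of $h(x)=-x_{1}-x_{2}$. Let $\gamma_{m}$ be
the infimum of $\gap(D)$ over all nonempty finite sets $D$ contained in
$m$ consecutive layers. The following two propositions are proved in
secs.~\ref{sec:perc} and \ref{sec:slab}, using nothing from
secs.~\ref{sec:ergodicity} and \ref{sec:decay}.

\begin{proposition}\label{proposition:perc}
There is an absolute constant $\varepsilon_{0}\in(0,1)$ such that
\[
(n+1)^{-1}\leq\theta_{n}(p_{c})\leq Cn^{-\varepsilon_{0}}\qquad(n\geq1).
\]
For each $p>p_{c}$ there is an integer $\ell$ with $1\leq\ell\leq
C(p-p_{c})^{-2/\varepsilon_{0}}$ such that $\theta_{n}(p)\leq
e^{1-n/\ell}$ for all $n$.
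\end{proposition}

\begin{proposition}\label{proposition:slab}
There is an absolute constant $\kappa_{0}$ such that $\gamma_{m}\geq
m^{-\kappa_{0}}$ for all $m\geq1$ and all $p\geq p_{c}$.
\end{proposition}

\section{Stationary Measures and Complete Convergence}
\label{sec:ergodicity}

\subsection{Resets at Sites of Bounded Depth}\label{ssec:killing}
Let $\lambda_{L}$ be the least value of $\gap(D)$ over nonempty sets $D$
of sites that can be reached from the origin by paths of at most $L$
steps. It is positive for every $p$, being a minimum of finitely many
positive numbers, and $\lambda_{L}\geq\gamma_{L+1}$. Put
$b=-\log\min(p,q)$.

The next lemma is an $L^{2}$ bound for a killed semigroup. Such bounds
are used for the stationary process in \cite{CMRT,Ch}, and the idea of
applying a gap estimate only on a set of good configurations occurs in
\cite{BCMRT}.

\begin{lemma}\label{lemma:FK}
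Fix a site $x$ and an integer $L\geq1$, and let
$R_{t}=\int_{0}^{t}\one\{d_{x}(\xi_{s})\leq L\}\,ds$. For all $p$,
$\sigma$ and $t$,
\[
E^{\sigma}\big[e^{\lambda_{L}R_{t}};\ \tau_{x}>t\big]\leq e^{bL^{2}}.
\]
\end{lemma}

\begin{proof}
Let $B$ be the set of ancestors of $x$ at most $L$ steps away, so that
$|B|\leq2L^{2}$. Condition on the trajectory $\omega_{s}$ of the
ancestors $L+1$ steps away. It is piecewise constant, and independent of
the clocks and coins in $B\cup\{x\}$. The spins in $B$ then form a Markov
chain whose generator $\mathcal{L}^{\omega_{s}}$ at time $s$ is
self-adjoint in $L^{2}(\{0,1\}^{B},\nu_{p})$. Given their trajectory, the
event $\tau_{x}>t$ has probability
$\exp(-\int_{0}^{t}c_{x}(\xi_{s})\,ds)$.

Fix $\omega$ and apply Lemma \ref{lemma:cubes} to $B\cup\{x\}$. The site
$x$ is free exactly when $d_{x}\leq L$. Consider a cube on which it is
free, and a function $g$ of the spins in $N\setminus\{x\}$. The function
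$(\eta(x)-p)g(\eta)$ has mean zero, and its Poincar\'e inequality on $N$
reads
\[
\mathcal{E}_{N\setminus\{x\}}(g)+\nu_{p}(c_{x}g^{2})\geq
\lambda_{L}\,\nu_{p}(g^{2}).
\]
Consequently the self-adjoint operator
$\mathcal{L}^{\omega}-c_{x}+\lambda_{L}\one\{d_{x}\leq L\}$ is
nonpositive on these cubes. On the other cubes it is plainly nonpositive.

By the Feynman--Kac formula, the conditional expectation that we must
bound is the value at $\sigma|_{B}$ of a function obtained by applying
finitely many $L^{2}$ contractions to the constant $1$. This value is at
most $\nu_{p}(\sigma|_{B})^{-1/2}\leq e^{bL^{2}}$.
\end{proof}

\begin{corollary}\label{corollary:reset}
If $d=d_{x}(\sigma)\leq L$, then
\begin{equation}\label{eq:reset}
P^{\sigma}\{\tau_{x}>t\}\leq
2(d+1)^{2}\theta_{L+1-d}+\exp\{bL^{2}-\lambda_{L}t/2\}.
\end{equation}
For the initial law $\nu_{p}$ the same bound holds with first term
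$2\theta_{L+1}$.
\end{corollary}

\begin{proof}
By (\ref{eq:tight}), or by stationarity in the second case, and Markov's
inequality for $t-R_{t}$, the first term bounds the probability that
$R_{t}<t/2$. By Lemma \ref{lemma:FK} the second term bounds the
probability that $R_{t}\geq t/2$ and $\tau_{x}>t$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:1}}\label{ssec:thm1}
If $p\geq p_{c}$, then $\theta_{n}\to0$ by Proposition
\ref{proposition:perc}. Letting $t\to\infty$ and then $L\to\infty$ in
(\ref{eq:reset}) shows that $\tau_{x}<\infty$ almost surely for every
$x\notin F(\sigma)$. Convergence to $\mu^{\sigma}$ now follows from
(\ref{eq:tv}). Clearly $\mu^{\sigma}=\nu_{p}$ if and only if $F(\sigma)$
is empty.

Now let $p$ be arbitrary and $f$ local. If $x\in F(\sigma)$, then $x$ has
a frozen parent with spin $0$, so $c_{x}=0$ almost surely under
$\mu^{\sigma}$. If $x\notin F(\sigma)$, then its spin is Bernoulli-$p$
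and independent of the others. In both cases $c_{x}(\nu_{x}f-f)$ has
integral zero. So each $\mu^{\sigma}$ is stationary, and so is every
mixture.

Conversely, let $\mu$ be stationary. By the ergodic theorem, under
$P^{\mu}$ the ratio $R_{t}/t$ converges to the conditional probability of
$\{d_{x}(\xi_{0})\leq L\}$ given the invariant $\sigma$-algebra. This
limit is almost surely positive on $\{d_{x}(\xi_{0})\leq L\}$. On the
other hand, Lemma \ref{lemma:FK} shows that
$\{R_{\infty}=\infty,\ \tau_{x}=\infty\}$ is a null event. Since $L$ and
$x$ are arbitrary, for $\mu$-almost every $\sigma$ all sites outside
$F(\sigma)$ are reset almost surely. By (\ref{eq:tv}) and stationarity,
$\mu=\int\mu^{\sigma}\,\mu(d\sigma)$. \qed

\section{Decay of Correlations}\label{sec:decay}

\subsection{A Drift Inequality}\label{ssec:drift}
The proof of exponential decay in \cite{KL} rests on the downward drift
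of the size of an obstructing $0$-cluster, which is established there for
$p>2/3$. We follow the same cluster, but weight its sites exponentially
and observe it only at widely spaced times.

Fix $p>p_{c}$, take $\ell$ from Proposition \ref{proposition:perc}, and
set $a=1/(4\ell)$. With $|\cdot|$ the $\ell^{1}$ norm, define
\[
\Phi_{x}(\sigma)=\sum_{y\in K_{x}(\sigma)}e^{a|y-x|}\geq1.
\]
At most $n+1$ sites of $K_{0}$ lie at distance $n$ from the origin, and
none do unless $d_{0}\geq n$. Hence
\begin{equation}\label{eq:M}
M:=\|\Phi_{0}\|_{L^{2}(\nu_{p})}\leq
\sum_{n\geq0}(n+1)e^{an}\theta_{n}^{1/2}\leq C\ell^{2}.
\end{equation}

\begin{lemma}\label{lemma:drift}
There is a time $T\leq Cb\,\ell^{2\kappa_{0}+4}$ such that whenever
$x\notin F(\sigma)$,
\[
E^{\sigma}[\Phi_{x}(\xi_{T});\ \tau_{x}>T]\leq\tfrac12\Phi_{x}(\sigma).
\]
\end{lemma}

\begin{proof}
Choose integers $1\leq r\leq L\leq C\ell^{2}$ so that
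\[
M(r+1)e^{-ar}\leq\tfrac14
\qquad\text{and}\qquad
2r^{2}\theta_{L-r}\leq(32M^{2})^{-1}.
\]
Put $T=2\lambda_{L}^{-1}(bL^{2}+\log(32M^{2}))$. The bound on $T$ follows
from Proposition \ref{proposition:slab}. By (\ref{eq:reset}),
\begin{equation}\label{eq:shallow}
P^{\sigma}\{\tau_{y}>T\}\leq(4M)^{-2}\qquad\text{whenever }
d_{y}(\sigma)<r.
\end{equation}

Suppose that $\tau_{x}>T$. By Lemma \ref{lemma:regen}(ii), each site of
$K_{x}(\xi_{T})$ belongs to $K_{y}(\zeta_{T})$ for some $y\in
K_{x}(\sigma)$ with $\tau_{y}>T$. Distances add along paths, so
\[
\Phi_{x}(\xi_{T})\one\{\tau_{x}>T\}\leq\sum_{y\in K_{x}(\sigma)}
e^{a|y-x|}\,\one\{\tau_{y}>T\}\,\Phi_{y}(\zeta_{T}).
\]
Lemma \ref{lemma:regen}(i) and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
E^{\sigma}[\Phi_{x}(\xi_{T});\ \tau_{x}>T]\leq M\sum_{y\in K_{x}(\sigma)}
e^{a|y-x|}P^{\sigma}\{\tau_{y}>T\}^{1/2}.
\end{equation}
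By (\ref{eq:shallow}), the terms with $d_{y}(\sigma)<r$ contribute at
most $\Phi_{x}(\sigma)/4$. Each remaining $y$ has an ancestor $z\in
K_{x}(\sigma)$ exactly $r$ steps away, and a given $z$ arises from at
most $r+1$ sites $y$. So these terms contribute at most
$M(r+1)e^{-ar}\Phi_{x}(\sigma)\leq\Phi_{x}(\sigma)/4$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:2}}\label{ssec:thm2}
By Lemma \ref{lemma:drift} and the Markov property,
$P^{\sigma}\{\tau_{x}>kT\}\leq2^{-k}\Phi_{x}(\sigma)$ for all $k\geq0$.
With $\alpha=(\log2)/T$ this gives
\begin{equation}\label{eq:phiBound}
P^{\sigma}\{\tau_{x}>t\}\leq2\,\Phi_{x}(\sigma)\,e^{-\alpha t}.
\end{equation}
If $d=d_{x}(\sigma)$, then $\Phi_{x}(\sigma)\leq2^{d+1}e^{d/4}\leq2e^{d}$.
Together with (\ref{eq:tv}), this proves (\ref{eq:main}). For $p'>p_{c}$
there are $\nu_{p'}$-almost surely no frozen sites, and
\[
P^{\nu_{p'}}\{\tau_{x}>t\}\leq\theta_{\lceil\alpha t/2\rceil}(p')
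+4e^{-\alpha t/2}.
\]
So (\ref{eq:quench}) follows from Proposition \ref{proposition:perc}.
\qed

\medskip
To see that $p'>p_{c}$ is needed, note that $\tau_{0}$ is independent of
the initial spin and the coins at the origin. So under $P^{\nu_{p'}}$ the
mean of $\xi_{t}(0)$ is $p+(p'-p)P^{\nu_{p'}}\{\tau_{0}>t\}$. By
(\ref{eq:speed}),
\begin{equation}\label{eq:lower}
P^{\nu_{p'}}\{\tau_{0}>t\}\geq\tfrac12\theta_{n}(p')\qquad\text{for }
n\geq2t,
\end{equation}
and for $p'\leq p_{c}$ the right side is at least $1/(2n+2)$.

\subsection{Proof of Theorem \ref{theorem:3}}\label{ssec:thm3}
The same independence gives
\begin{equation}\label{eq:cov}
\Cov_{\nu_{p}}(\xi_{0}(0),\xi_{t}(0))=pq\,P^{\nu_{p}}\{\tau_{0}>t\},
\end{equation}
and by the spectral theorem this is at most $pq\,e^{-t\gap(p)}$.

(a) The square lies in $2n-1$ layers, so the lower bound is contained in
Proposition \ref{proposition:slab}. For the upper bound, let the origin
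be the northeast corner. Then (\ref{eq:cov}) holds for the chain on the
square, and so does (\ref{eq:lower}) with $n-1$ in place of $n$. Taking
$t=(n-1)/2$ shows that the gap $g$ at $p_{c}$ satisfies
$e^{-g(n-1)/2}\geq1/(2n)$.

(b) For $p\in(p_{c},3/4]$ the constant $b$ is bounded. So Lemma
\ref{lemma:drift} and the bound on $\ell$ give $\alpha\geq
c(p-p_{c})^{\kappa}$ for a suitable $\kappa\geq\kappa_{0}$. By
(\ref{eq:tv}), (\ref{eq:M}) and (\ref{eq:phiBound}), every local function
$f$ satisfies
\[
\|e^{t\mathcal{L}}f-\nu_{p}(f)\|_{L^{2}(\nu_{p})}=O(e^{-\alpha t}).
\]
Hence the spectral measure of $f-\nu_{p}(f)$ gives no mass to
$[0,\alpha)$. Local functions are dense, so $\gap(p)\geq\alpha$.

For the upper bound, obtain the zeros at parameter $p$ from those at
$p_{c}$ by retaining each with probability $q/\beta_{c}$. This shows that
$\theta_{n}(p)\geq(q/\beta_{c})^{n}/(n+1)$. By (\ref{eq:lower}) and
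(\ref{eq:cov}), $\gap(p)\leq2\log(\beta_{c}/q)\leq8(p-p_{c})$.

(c) The lower bound follows from (\ref{eq:lower}), (\ref{eq:cov}) and
Proposition \ref{proposition:perc}. For the upper bounds take $L=\lfloor
t^{1/(\kappa_{0}+3)}\rfloor$ in Corollary \ref{corollary:reset}. Then
$\lambda_{L}t\geq cL^{3}$, so the exponential term is at most $C/L$. In
equilibrium the first term is at most $CL^{-\varepsilon_{0}}$. For a
fixed $\sigma$ with $d=d_{x}(\sigma)\leq L/2$ it is at most
$C(d+1)^{2}L^{-\varepsilon_{0}}$, and for $d>L/2$ this last quantity
exceeds $1$ anyway. So (c) holds with
$\varepsilon=\varepsilon_{0}/(\kappa_{0}+3)$. \qed

\section{Critical Oriented Percolation}\label{sec:perc}

This section concerns the measure $\nu_{p}$ alone. Duminil-Copin, Tassion
and Teixeira \cite{DTT} proved the box-crossing property and polynomial
decay for critical oriented \emph{bond} percolation. We need site
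percolation, so we prove the required part of their results here. The
arguments of secs.~\ref{ssec:rsw} and \ref{ssec:widths} follow theirs in
outline. See \cite{Gr} for the Harris and BK inequalities and Russo's
formula.

Call a site \emph{open} if its spin is $0$. Use the coordinates
$u=x_{1}-x_{2}$ (horizontal) and $h=-x_{1}-x_{2}$ (vertical). The sites
are then the pairs $(u,h)$ with $u+h$ even, and a path steps from $(u,h)$
to $(u\pm1,h+1)$. Two paths that exchange their left--right order must
share a site. The model is invariant under reflections in horizontal and
vertical integer lines.

At $q=\beta_{c}$, let $V(m,n)$ be the probability that a rectangle of
width $m$ and height $n$ contains an open path from bottom to top. Let
$H(m,n)$ be the probability that it contains an open path from left to
right. In both cases we take the maximum over rectangles with integer
corners.

\subsection{Crossings of Rectangles}\label{ssec:rsw}

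\begin{lemma}\label{lemma:rsw}
There is $\delta>0$ such that $\min\{V(4m,n),H(m,2n)\}\leq1-\delta$ for
all $m\geq1$ and $n\geq0$.
\end{lemma}

\begin{proof}
Suppose that both probabilities tend to $1$ along a sequence
$(m_{k},n_{k})$. Then $m_{k},n_{k}\to\infty$, since a crossing is
impossible if its starting side is closed. After passing to a
subsequence, choose horizontal and vertical units of length that are
divisible by $2\cdot k!$ and within a factor $2$ of $m_{k}$ and $n_{k}$.
A rectangle with rational corners in these units has even integer corners
for large $k$. All lengths in this proof are positive rationals in these
units.

Call a sequence of events \emph{likely} if its probability tends to $1$
along a fixed nonprincipal ultrafilter. Finite intersections of likely
events are likely. By Harris' inequality, if a finite union of events
increasing in the open sites is likely, then one of them is likely (the
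\emph{square root trick}). Let $\mathsf{V}(a,t)$ and $\mathsf{H}(a,t)$ be
the statements that a vertical crossing, respectively a left-to-right
crossing, of $[0,a]\times[0,t]$ is likely. By assumption, each statement
holds for some $(a,t)$.

\smallskip
\emph{Step 1. If $a<a'$, then $\mathsf{V}(a,2t)$ and $\mathsf{H}(a',t)$
cannot both hold.}
Suppose that they do, and put $d=a'-a$. Call $(i,j)\in\zz{Z}^{2}$ good if
$[id,id+a]\times[jt,(j+2)t]$ is crossed vertically and each of the two
rectangles
\[
[i'd,\,i'd+a']\times[(j+1)t,(j+2)t],\qquad i'\in\{i-1,i\},
\]
is crossed both from left to right and from right to left. Suppose that
$(i,j)$ and $(i\pm1,j+1)$ are good. Their vertical crossings both
traverse one of these two rectangles from bottom to top. Either they meet
there, or one of the horizontal crossings leads from the first to the
second. So an infinite oriented path of good pairs yields an infinite
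open path.

Goodness is likely, and its range of dependence does not depend on $k$. A
finite-range field of density close enough to $1$ dominates a product
field of any given density less than $1$ \cite{LSS}. The probability of
goodness is continuous in $q$. Hence, for a suitable $k$, the good pairs
percolate at some $q<\beta_{c}$, which is impossible.

\smallskip
\emph{Step 2. If $\mathsf{H}(a,t_{0})$ holds and $\mathsf{H}(a,t)$ fails
for some $t$, then $\mathsf{V}(a,t')$ holds for all $t'$.}
Cover $[0,t_{0}]$ by intervals of length $s=t/3$. By the square root
trick and translation, for some $j$ it is likely that $[0,a]$ is crossed
from left to right by a path starting at a height in $[0,s]$ and ending
at a height in $[js,(j+1)s]$. Since $\mathsf{H}(a,3s)$ fails, $j\geq3$.

Translate this event upward by $i(j-1)s$ for $i=0,1,\dotsc$, reflecting
it when $i$ is odd. Any fixed number of the resulting crossings
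$\Gamma_{i}$ are likely to exist together. The path $\Gamma_{i+1}$ starts
within the range of heights of $\Gamma_{i}$, on the side where
$\Gamma_{i}$ ends, and it ends no lower than $\Gamma_{i}$. So the two
meet. Also $\Gamma_{i+2}$ starts no lower than the end of $\Gamma_{i}$,
so the meetings occur in order. This gives vertical crossings of any
prescribed height.

\smallskip
\emph{Step 3.} Suppose that $\mathsf{H}(a,t_{0})$ holds. Then
$\mathsf{H}(a/2,t)$ holds for every $t$, for otherwise Step 2 would give
$\mathsf{V}(a/2,2t_{0})$, contrary to Step 1. By Step 1 again, the
infimum of the $a'$ for which $\mathsf{V}(a',t)$ holds for some $t$ is
positive. It is also finite. After a rational change of horizontal unit
we may therefore fix $t$ such that $\mathsf{V}(20,4t)$ holds and
$\mathsf{V}(19,t)$ fails.

Let $G$ be the event that $[-10,10]\times[-t,t]$ has a vertical crossing
whose lower half meets both lines $u=\pm9$, and which has $u\geq0$ at
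height $0$. Any vertical crossing of this rectangle realizes $G$ or its
mirror image, or else its lower half crosses $[-9,10]\times[-t,0]$ or
$[-10,9]\times[-t,0]$ vertically. By the square root trick, $G$ is
likely. A further application of the trick gives $\mathsf{H}(18,t)$.

Consider the open left-to-right crossings of $[0,18]\times[0,t]$ that
touch the vertical sides only at their endpoints. Regard each as a
function of $h\in[0,t]$, equal to $0$ before it starts and to $18$ after
it ends. These functions are closed under pointwise minimum, so if there
are any, there is a least one. Let $\Gamma$ be a possible value of the
least crossing, starting at $(0,h_{0})$. The event that $\Gamma$ is the
least crossing depends only on the sites in
\[
E_{\Gamma}=\{(u,h): h_{0}\leq h\leq t,\ 0\leq u\leq\Gamma(h)\}.
\]

Suppose that the translate of $G$ by $(0,h_{0})$ occurs. Its path is
weakly to the right of $\Gamma$ at height $h_{0}$ and stays in $u\leq10$.
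So it meets $\Gamma$, and until it does so it avoids $E_{\Gamma}$. It has
visited $u=-9$ earlier. Let $G_{\Gamma}$ be the event that some path from
the line $u=-9$, starting at height at least $-t$, reaches $\Gamma$ with
all sites before the last open and outside $E_{\Gamma}$. We have shown
that $G_{\Gamma}$ is at least as probable as $G$, and it is independent
of the sites in $E_{\Gamma}$.

Summing over $\Gamma$ shows that a left-to-right crossing of
$[-9,18]\times[-t,t]$ is likely. Thus $\mathsf{H}(27,2t)$ and
$\mathsf{V}(20,4t)$ both hold, contrary to Step 1.
\end{proof}

\subsection{The Width Function}\label{ssec:widths}
We may assume that $\delta\leq p_{c}^{3}$. Let $w(n)$ be the least
$w\geq1$ with $H(w,2n)\leq1-\delta$; it is nondecreasing in $n$. Then
also $V(2w(n),n)\leq1-\delta$. For $w(n)=1$ this holds because the bottom
side may be closed. For $w(n)\geq2$ it follows from Lemma \ref{lemma:rsw}
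with $m=w(n)-1$.

\begin{lemma}\label{lemma:width}
For all $n\geq0$ and $r\geq1$:
\begin{enumerate}
\item[(i)] $H(2rw(n),2n)\leq(1-\delta)^{r}$.
\item[(ii)] For $q\leq\beta_{c}$, the probability that no open path of
$n$ steps starts in a given horizontal segment with integer endpoints and
length at most $rw(n)$ is at least $\delta^{3r+5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $w=w(n)$. A crossing in (i) crosses $r$ disjoint rectangles of
width $w$. In (ii), take the segment to be $[0,rw]$. A path starting
there either crosses a strip $[jw,(j+1)w]$ with $-1\leq j\leq r$, in one
of two directions, or stays in a strip $[(j-1)w,(j+1)w]$ with $0\leq
j\leq r$. Each of these $3r+5$ events has probability at most $1-\delta$.
Now apply Harris' inequality.
\end{proof}

We claim that for some absolute integer $K\geq3$,
\begin{equation}\label{eq:growth}
w(Kn)\geq3w(n)\qquad\text{for all } n\geq1.
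\end{equation}
Suppose that this fails for some $n$, and put $a=2rw(Kn)\leq6rw(n)$ and
$T=Kn$. By Lemma \ref{lemma:width}, applied in the second case to
$\lfloor K/2\rfloor$ disjoint groups of layers,
\[
H(a,2T)\leq(1-\delta)^{r},\qquad
V(3a,T)\leq(1-\delta^{54r+5})^{\lfloor K/2\rfloor}.
\]
Choosing first $r$ and then $K$ makes both bounds as small as we please.
Tile the plane with $a\times T$ cells. An infinite open path that visits
$[0,a]\times[0,T]$ must cross $[-a,0]\times[0,2T]$ or
$[a,2a]\times[0,2T]$ outward, or cross $[-a,2a]\times[T,2T]$ vertically.
Call a cell bad if the corresponding event occurs. Badness has small
probability, and its range of dependence is an absolute constant. By a
Peierls argument there is no infinite chain of touching bad cells, and so
no infinite open path. By continuity this remains true for some
$q>\beta_{c}$, which is impossible. This proves (\ref{eq:growth}).

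\subsection{Proof of Proposition \ref{proposition:perc}}
\label{ssec:propPerc}
Let $q=\beta_{c}$, $n_{k}=K^{k}$ and $w_{k}=w(n_{k})$. Let $E_{k}$ be the
event that neither $[w_{k},2w_{k}]\times[0,2n_{k}]$ nor its mirror image
is crossed outward, and that $[-2w_{k},2w_{k}]\times[n_{k},2n_{k}]$ is
not crossed vertically. By Lemma \ref{lemma:width}(ii) and Harris'
inequality, $E_{k}$ has probability at least $\delta^{19}$. By
(\ref{eq:growth}) these events depend on disjoint sets of sites. On
$E_{k}$ we have $d_{0}<2n_{k}$. Hence
$\theta_{2n_{k}}\leq(1-\delta^{19})^{k+1}$, which gives
$\theta_{n}(p_{c})\leq Cn^{-\varepsilon_{0}}$ for some
$\varepsilon_{0}\in(0,1)$.

A union bound over the $n$th site of a path gives, for every $p$,
\begin{equation}\label{eq:submult}
\theta_{n+n'}\leq(n+1)\theta_{n}\theta_{n'}.
\end{equation}
If $(n+1)\theta_{n}<1$ at $p_{c}$, then the same would hold at some
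$p<p_{c}$, and (\ref{eq:submult}) would rule out percolation there. This
proves the lower bound.

For $p>p_{c}$ we use the method of \cite{DRT}, which rests on the
following inequality \cite{OSSS}. If a randomized algorithm determines an
event $E$ by querying independent bits, and queries each bit with
probability at most $\varrho$, then
\[
P(E)(1-P(E))\leq\varrho\sum_{y}P\{y\text{ is pivotal for }E\}.
\]
Take $E=\{d_{0}\geq n\}$, which depends on the ancestors of the origin in
layers $1,\dotsc,n$. Choose one of these layers $k$ uniformly, query it,
and then explore all open paths leading upward and downward from it. A
site in layer $j$ is queried with probability at most $\theta_{|j-k|}$.
So for all $q\leq\beta_{c}$ we may take
$\varrho=\frac2n\sum_{i<n}\theta_{i}(p_{c})\leq Cn^{-\varepsilon_{0}}$.
Since $1-\theta_{n}\geq p_{c}^{2}$, Russo's formula gives
$\frac{d}{dq}\log\theta_{n}\geq cn^{\varepsilon_{0}}$. Therefore
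\[
\theta_{n}(p)\leq\exp\{-c(p-p_{c})n^{\varepsilon_{0}}\}.
\]
For $\ell=\lceil C(p-p_{c})^{-2/\varepsilon_{0}}\rceil$ with $C$ large,
it follows that $(\ell+1)\theta_{\ell}\leq(\ell+1)
\exp\{-c\ell^{\varepsilon_{0}/2}\}\leq e^{-1}$. Now (\ref{eq:submult})
gives $\theta_{n}\leq e^{-\lfloor n/\ell\rfloor}$. \qed

\section{Relaxation in a Slab}\label{sec:slab}

We prove Proposition \ref{proposition:slab} by bisection, as in
\cite{CMRT}, losing a constant factor at each scale, as in the treatment
of the critical Ising model by Lubetzky and Sly \cite{LuS}. The usual
two-block estimate requires that, with probability bounded below, no
$0$-path crosses the overlap of the blocks. At $p_{c}$ this fails in a
wide slab. We replace it by a second drift inequality, which needs the
overlap to be uncrossed only locally.

\subsection{Reduction to Two Blocks}\label{ssec:blocks}
Let $p\geq p_{c}$ and $m\geq2$, and let $D$ be a finite subset of
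$\{0\leq h<m\}$. All spins outside $D$ equal $1$. Put
$n=\lfloor(m+1)/3\rfloor$, so that $2n-1\leq m-n\leq3m/4$, and define
\[
D_{0}=D\cap\{h<n\},\qquad A=D\setminus D_{0},\qquad B=D\cap\{h<2n-1\}.
\]
On $L^{2}(\{0,1\}^{D},\nu_{p})$ let $\Pi_{A}$ be the orthogonal
projection that averages over the spins in $A$. Let $\Pi_{B}$ be the one
that averages over the cubes of Lemma \ref{lemma:cubes} for the set $B$,
with the spins outside $B$ fixed.

The constraints in $A$ involve no spins of $D_{0}$, and each of $A$ and
$B$ lies in $m-n$ consecutive layers. Keeping in $\mathcal{E}_{D}$ only
the terms from $A$, and then only those from $B$, we obtain
\begin{equation}\label{eq:twoBlock}
2\,\mathcal{E}_{D}(f)\geq\gamma_{m-n}
\big(\|f-\Pi_{A}f\|^{2}+\|f-\Pi_{B}f\|^{2}\big).
\end{equation}

\begin{lemma}\label{lemma:angle}
There is an absolute constant $\rho<1$ such that $\Pi_{A}\Pi_{B}\Pi_{A}$
has norm at most $\rho$ on functions of mean zero.
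\end{lemma}

\begin{proof}[Proof of Proposition \ref{proposition:slab}]
For orthogonal projections,
$\|\Pi_{A}+\Pi_{B}\|\leq1+\|\Pi_{A}\Pi_{B}\Pi_{A}\|^{1/2}$. Apply this on
the functions of mean zero. By Lemma \ref{lemma:angle}, the sum of
squares in (\ref{eq:twoBlock}) is at least $(1-\sqrt{\rho})\Var f$. Hence
$\gamma_{m}\geq\frac12(1-\sqrt{\rho})\gamma_{m-n}$. Since $\gamma_{1}=1$
and $m-n\leq3m/4$, induction gives $\gamma_{m}\geq m^{-\kappa_{0}}$,
where $(3/4)^{\kappa_{0}}=\frac12(1-\sqrt{\rho})$.
\end{proof}

The rest of this section is the proof of Lemma \ref{lemma:angle}.

\subsection{The Two-Block Chain}\label{ssec:chain}
The operator $\Pi_{A}\Pi_{B}\Pi_{A}$ vanishes on the kernel of $\Pi_{A}$.
On functions of the spins in $D_{0}$, it is the transition operator of a
reversible chain $\eta_{0},\eta_{1},\dotsc$ on $\{0,1\}^{D_{0}}$. In each
\emph{round} of this chain, fresh spins are drawn in $A$, and then all
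sites of $D_{0}$ that are free in $B$ are reset with fresh coins. Let $Y$
be the set of sites in layer $n$ at which a $0$-path of $n$ sites begins
in the fresh sample. A site $x\in D_{0}$ is reset unless some $0$-path
from a parent of $x$ contains a site of $Y$.

Let $\tau_{x}$ now denote the first round in which $x$ is reset, and
define $\zeta_{k}$ on $D_{0}$ with spare coins as before. Lemma
\ref{lemma:regen} remains true for this chain, for paths in $D_{0}$. Part
(i) holds because the rounds in which $x$ is reset are determined by the
samples in $A$ and by the ancestors of $x$. For part (ii), suppose that
$x$ is reset in some round and that its parent $y\in D_{0}$ has spin $0$
at the end of that round or a later one. If $y$ had spin $1$ just before
the reset of $x$, it has since been reset. If it had spin $0$, it was
free, and was reset together with $x$.

As in (\ref{eq:tv}), the total variation distance from $\nu_{p}$ after
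$k$ rounds is at most $\sum_{x\in D_{0}}P^{\sigma}\{\tau_{x}>k\}$. We
shall find an absolute constant $k$ such that
\begin{equation}\label{eq:goal}
P^{\sigma}\{\tau_{x}>jk\}\leq C_{D}\,2^{-j}\qquad\text{for all }
\sigma,\ x\in D_{0},\ j\geq0,
\end{equation}
where $C_{D}<\infty$ may depend on $D$ in any way. It then follows that
all eigenvalues on functions of mean zero are at most $\rho=2^{-1/k}$,
which is Lemma \ref{lemma:angle}.

\subsection{Itineraries}\label{ssec:itineraries}
Fix $x\in D_{0}$. Choose an absolute integer $r_{0}$ with
$(1-\delta)^{r_{0}}\leq80^{-2}$, and put $W=2r_{0}w(n-1)+1$. For
$j\in\zz{Z}$, let \emph{line $j$} be the vertical line $u=u(x)+jW$. The
\emph{itinerary} of a path that starts on one of these lines is the
sequence of lines it visits, with consecutive repetitions deleted. It is
a nearest-neighbor walk $s$ on $\zz{Z}$, and we write $|s|$ for its
number of steps.

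For a walk $v$ with $|v|\geq1$, let $E_{k}(v)$ be the event that
$\zeta_{k}$ has a $0$-path in $D_{0}$ that starts on a line and has
itinerary $v$. Each step of $v$ requires a crossing of a specified
rectangle of width $W-1$ and height $n-1$, and these crossings use
disjoint sites. Since $\zeta_{k}$ has law $\nu_{p}$ and $q\leq\beta_{c}$,
Lemma \ref{lemma:width}(i) and the BK inequality give
\begin{equation}\label{eq:BK}
P^{\sigma}(E_{k}(v))\leq80^{-2|v|}.
\end{equation}

Call a path $x,x_{1},\dotsc,x_{i}$, with $i\geq0$, \emph{admissible} for
$\eta$ if $x_{1},\dotsc,x_{i}$ lie in $D_{0}$ and have spin $0$ in
$\eta$. Let $S(\eta)$ be the set of itineraries of admissible paths. It
is finite and closed under taking prefixes. Define
\[
\Psi(\eta)=\sum_{s\in S(\eta)}20^{|s|}\geq1.
\]
By the Markov property, (\ref{eq:goal}) with $C_{D}=\max\Psi$ is a
consequence of the next lemma.

\begin{lemma}\label{lemma:drift2}
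There is an absolute constant $k$ such that for all $\sigma$,
\[
E^{\sigma}[\Psi(\eta_{k});\ \tau_{x}>k]\leq\tfrac12\Psi(\sigma).
\]
\end{lemma}

\begin{proof}
For $j\in\zz{Z}$ let $Z_{j}=1+\sum_{v}20^{|v|}\one_{E_{k}(v)}$, the sum
being over the walks $v$ from $j$ with $|v|\geq1$. By (\ref{eq:BK}),
\[
\|Z_{j}\|_{2}\leq\sum_{i\geq0}2^{i}\,20^{i}\,80^{-i}=2.
\]
For $s\in S(\sigma)$, let $e(s)$ be the endpoint of $s$. Let $O(s)$ be
the event that $s$ is the itinerary of some path admissible for $\sigma$
none of whose sites, $x$ included, is reset in the first $k$ rounds.

Suppose that $\tau_{x}>k$, and split a path admissible for $\eta_{k}$ as
in Lemma \ref{lemma:regen}(ii). Its initial part has an itinerary $s\in
S(\sigma)$ for which $O(s)$ occurs. If the full itinerary is longer than
$s$, then it continues with a step to $e(s)\pm1$, and from its arrival on
that line the path is a $0$-path of $\zeta_{k}$. Therefore
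\[
\Psi(\eta_{k})\one\{\tau_{x}>k\}\leq\sum_{s\in S(\sigma)}20^{|s|}\,
\one_{O(s)}\,\big(1+20Z_{e(s)+1}+20Z_{e(s)-1}\big),
\]
and by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS2}
E^{\sigma}[\Psi(\eta_{k});\ \tau_{x}>k]\leq
81\sum_{s\in S(\sigma)}20^{|s|}\,P^{\sigma}(O(s))^{1/2}.
\end{equation}

Call $s\in S(\sigma)$ \emph{terminal} if it has no extension by two steps
in $S(\sigma)$. Distinct itineraries have distinct two-step extensions.
So the nonterminal ones contribute at most
$81\cdot20^{-2}\Psi(\sigma)\leq\Psi(\sigma)/4$ to (\ref{eq:CS2}). It
remains to choose $k$ so that
\begin{equation}\label{eq:terminal}
P^{\sigma}(O(s))\leq324^{-2}\qquad\text{for every terminal } s.
\end{equation}

Fix a terminal $s$, and write $e=e(s)$. Let $G$ be the set of sites on
line $e$ that are endpoints of paths admissible for $\sigma$ with
itinerary $s$. On $O(s)$, some site of $G$ is not reset in the first $k$
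rounds. Because $s$ is terminal, every $0$-path of $\sigma$ in $D_{0}$
that begins at a parent of a site of $G$ stays strictly between lines
$e-2$ and $e+2$.

Fix $r\geq1$. Call round $j+1$ \emph{confined} if every $0$-path of
$\eta_{j}$ in $D_{0}$ that begins at a parent of a site of $G$ stays
strictly between lines $e-2-r$ and $e+2+r$. If the round is not confined,
then by Lemma \ref{lemma:regen}(ii), $\zeta_{j}$ has a $0$-path from line
$e+2$ to line $e+2+r$, or from line $e-2$ to line $e-2-r$. Such a path
crosses $r$ disjoint rectangles of width $W-1$, so this has probability
at most $2\cdot80^{-2r}$. By Markov's inequality, the probability that
fewer than $k/2$ of the first $k$ rounds are confined is at most
$4\cdot80^{-2r}$.

In a confined round, all sites of $G$ are reset if $Y$ has no site on or
between lines $e-2-r$ and $e+2+r$. This window has length at most
$(2r+4)(2r_{0}+1)\,w(n-1)$. By Lemma \ref{lemma:width}(ii), $Y$ misses it
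with probability at least some $\pi(r)>0$ that depends only on $r$.
Whether a round is confined is known before its sample in $A$ is drawn.
Hence
\[
P^{\sigma}(O(s))\leq4\cdot80^{-2r}+(1-\pi(r))^{k/2}.
\]
Choosing first $r$ and then $k$ gives (\ref{eq:terminal}).
\end{proof}

\section{Open Problems}\label{sec:open}

The exponents in Theorem \ref{theorem:3} come from Lemma
\ref{lemma:rsw}, whose proof gives no value for $\delta$. We expect the
following sharper statement, which we have not proved.

\begin{conjecture}\label{conjecture:1}
The limit
\[
\lim_{p\downarrow p_{c}}\frac{\log\gap(p)}{\log(p-p_{c})}
\]
exists.
\end{conjecture}

By Theorem \ref{theorem:3}(b), all limit points lie in $[1,\kappa]$.

For $p<p_{c}$, Theorem \ref{theorem:1} describes the stationary measures
but not their domains of attraction. In that range $\theta_{n}$ does not
tend to zero, so (\ref{eq:tight}) no longer prevents the depth of a site
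from growing without bound. We do not know whether, for $p<p_{c}$, the
process started with all spins equal to $1$ converges to $\nu_{p}$.

\end{document}
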